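\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[A multiplier condition for analytic regularity]{A multiplier condition for analytic regularity of sums of squares, and the conjectures of Treves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Treves conjectured that the Poisson stratification decides whether a sum of squares of real analytic vector fields is analytic hypoelliptic, both locally and on compact manifolds. The local conjecture is known to fail in dimensions four and higher. We show that it fails in dimension three, and that the global conjecture fails in every dimension $n\geq 3$. The examples belong to a class of operators whose global Gevrey and analytic regularity we characterize by an $\mathcal{L}^{2}$-estimate on a commutator, of the kind introduced by Straube \cite{Straube08} for the $\overline{\partial}$-Neumann problem.
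\end{abstract}

\maketitle

\section{Introduction}

Let $X_{1},\dots,X_{N}$ be real vector fields with real analytic coefficients on a manifold $M$, and suppose that their iterated brackets span the tangent space at every point. The operator $P=-\sum X_{j}^{2}$ is then $C^{\infty}$ hypoelliptic (\cite{Hormander67}), but it need not be analytic hypoelliptic (\cite{BaouendiGoulaouic72, Metivier81}). We refer to \cite{BoveMughetti20b} for a survey.

For $s\geq 1$, denote by $G^{s}$ the Gevrey class of functions that locally satisfy $|\partial^{\alpha}u|\leq C^{|\alpha|+1}\alpha!^{s}$. Thus $G^{1}$ is the class of real analytic functions. We call $P$ \emph{$G^{s}$ hypoelliptic} if a distribution $u$ is of class $G^{s}$ on every open set on which $Pu$ is. When $M$ is compact, we call $P$ \emph{globally $G^{s}$ hypoelliptic} if $Pu\in G^{s}(M)$ implies $u\in G^{s}(M)$.

Treves proposed a geometric criterion in \cite{Treves99, Treves06}. Let $V_{k}\subset T^{*}M\setminus 0$ be the common zero set of the symbols of all brackets of length at most $k$, so that $V_{1}$ is the characteristic variety. The sets $V_{k}\setminus V_{k+1}$ are decomposed into analytic manifolds, the \emph{Poisson strata}, on which the symplectic form has constant rank. Its null directions foliate each stratum by bicharacteristic leaves. The local conjecture says that $P$ is analytic hypoelliptic if and only if every stratum is symplectic, that is, if and only if all leaves are points. Albano, Bove, and Mughetti disproved the sufficiency of this condition in dimensions $n\geq 4$ (\cite{ABM18}, see also \cite{BoveMughetti17}). In dimension three, Bove and Mughetti proved Gevrey regularity for a family of operators with monomial coefficients and singled out some of them as likely counterexamples (\cite{BoveMughetti20a, BoveMughetti20b}). Whether these operators have nonanalytic solutions was left open.

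The global conjecture (\cite{Treves06}) says that on a compact manifold, $P$ is globally analytic hypoelliptic if and only if every bicharacteristic leaf has compact closure in $T^{*}M$. Global regularity often holds where local regularity fails, in particular in the presence of symmetries (\cite{CordaroHimonas94, Christ94, BoveChinni22}), although it does not always hold (\cite{Christ96}). Chinni showed that the periodic versions of the operators in \cite{ABM18, BoveMughetti17} \emph{are} globally analytic hypoelliptic (\cite{Chinni22}). So these operators agree with the global conjecture, and to our knowledge that conjecture has remained open.

The positive regularity result below uses an idea from the $\overline{\partial}$-Neumann problem. Sobolev estimates there are proved by commuting a transversal vector field $T$ through the equation, and the only troublesome part of the commutator is its $T$-component (\cite{BoasStraube91}). Straube observed in \cite{Straube08} that the coefficient of this component need not be small pointwise. It suffices that it be small as a multiplier from the energy space to $\mathcal{L}^{2}$. (See \cite{LiuStraube} for a later application.) The size of a multiplier is a potential theoretic quantity, and the Poisson stratification does not determine it.

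We show that for a class of sums of squares on tori, a quantitative form of Straube's condition is not only sufficient for global $G^{s}$ regularity, but also necessary. This yields operators on $\T^{n}$, $n\geq 3$, whose strata are all symplectic and which are not globally analytic hypoelliptic. The same argument shows that
\begin{equation}\label{example}
\partial_{x}^{2}+\partial_{y}^{2}+(x\partial_{t})^{2}+(y^{3}\partial_{t})^{2}+(y^{2}t\partial_{t})^{2}
\end{equation}
is a counterexample to the local conjecture in $\R^{3}$. The choice of exponents in our examples is taken from \cite{ABM18, BoveMughetti20a}, and the role of the field $t\partial_{t}$ goes back to M\'{e}tivier \cite{Metivier81}. What we add is the construction of the singular solutions. After a Fourier transform in $t$, the equation obeys a maximum principle. The extremal function of the multiplier estimate can then be used to bound Fourier coefficients from \emph{below}, and no asymptotic expansion is needed.

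The main results are stated in section 2. Section 3 contains upper and lower bounds for the Fourier coefficients of solutions, and section 4 uses them to prove the characterization of global regularity. In section 5 we compute the Poisson strata and the multiplier estimate for the examples. Section 6 treats the local problem.

\section{A necessary and sufficient condition for global regularity}

Let $\T=\R/2\pi\mathbb{Z}$, and write points of $\T^{d}\times\T$ as $(x,t)$. Let $a_{j}$ and $b_{j}$ be finitely many real valued, real analytic functions on $\T^{d}$. Set $A=\sum a_{j}^{2}$ and $B=\sum b_{j}^{2}$, and assume that $A\not\equiv 0$. The sum of squares formed from the fields $\partial_{x_{i}}$, $a_{j}\partial_{t}$, and $b_{j}\sin t\,\partial_{t}$ is
\begin{equation}\label{P}
P=-\Delta_{x}-A(x)\partial_{t}^{2}-B(x)(\sin t\,\partial_{t})^{2}\;.
\end{equation}
At each point, some derivative of some $a_{j}$ is nonzero, so the bracket condition holds. For functions on $\T^{d}$ and $\tau\geq 1$, put
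\[
Q_{\tau}(v,z)=\int\left(\nabla v\cdot\nabla\overline{z}+\tau^{2}Av\overline{z}\right)dx\;,\qquad Q_{\tau}(v)=Q_{\tau}(v,v)\;.
\]
Norms without a subscript are $\mathcal{L}^{2}$-norms.

\begin{theorem}\label{main}
Let $s\geq 1$. The operator \eqref{P} is globally $G^{s}$ hypoelliptic if and only if there is a constant $C$ such that
\begin{equation}\label{mult}
\sum_{j}\|b_{j}v\|^{2}\leq C\tau^{-2/s}\,Q_{\tau}(v)
\end{equation}
for all $\tau\geq 1$ and all $v\in H^{1}(\T^{d})$. In particular, $P$ is globally analytic hypoelliptic if and only if $B\leq CA$ for some constant $C$.
\end{theorem}

To see the relation with \cite{Straube08}, take $T=\partial_{t}$. This field commutes with $\partial_{x_{i}}$ and with $a_{j}\partial_{t}$, whereas
\[
[T,\,b_{j}\sin t\,\partial_{t}]=(b_{j}\cos t)\,T\;.
\]
So the $b_{j}$ take the place of the mixed term in the complex Hessian of a defining function. The quantity $Q_{\tau}(v)$ is the energy of $v(x)e^{i\tau t}$ with respect to the fields that commute with $T$. Straube's condition asks that the multiplier be bounded by $\epsilon$ times the energy, modulo lower order terms. Condition \eqref{mult} prescribes the rate $\epsilon=C\tau^{-2/s}$ at frequency $\tau$.

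For the examples, fix integers $2\leq r<p<q$ and define $s_{0}>1$ by
\begin{equation}\label{s0}
\frac{1}{s_{0}}=\frac{1}{r}+\frac{r-1}{r}\cdot\frac{p-1}{q-1}\;.
\end{equation}
This is the exponent that occurs in \cite{ABM18}.

\begin{theorem}\label{global}
Let $n\geq 3$. On $\T^{n}$, with coordinates $(x_{1},\dots,x_{n-2},y,t)$, let $P$ be the sum of squares formed from the fields
\[
\partial_{x_{i}}\,,\quad\partial_{y}\,,\quad(\sin x_{i})^{r-1}\partial_{t}\,,\quad(\sin y)^{q-1}\partial_{t}\,,\quad(\sin y)^{p-1}\sin t\,\partial_{t}\;.
\]
Every Poisson stratum of $P$ is symplectic, and $P$ is globally $G^{s}$ hypoelliptic if and only if $s\geq s_{0}$. In particular, $P$ is not globally analytic hypoelliptic.
\end{theorem}

The leaves are points here, so Theorem \ref{global} disproves the global conjecture. Since local regularity implies global regularity, the case $n=3$ also disproves the local conjecture in dimension three. The next theorem does the latter with polynomial coefficients, and it locates the singularity.

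\begin{theorem}\label{local}
On $\R^{3}$, let
\[
P_{0}=-\partial_{x}^{2}-\partial_{y}^{2}-(x^{r-1}\partial_{t})^{2}-(y^{q-1}\partial_{t})^{2}-(y^{p-1}t\partial_{t})^{2}\;.
\]
Every Poisson stratum of $P_{0}$ is symplectic. For each $s$ with $1\leq s<s_{0}$, there is a function $u$ near the origin such that $P_{0}u\in G^{s}$, while $u$ is not of class $G^{s}$ in any neighborhood of the origin.
\end{theorem}

Up to sign, \eqref{example} is the case $(r,p,q)=(2,3,4)$, for which $s_{0}=6/5$.
\smallskip

\underline{\emph{Remark 1}:} If the last field in Theorem \ref{global} is omitted, the sets $V_{k}$ do not change (see section 5). But now $B=0$, and the operator is globally analytic hypoelliptic. Hence no criterion that depends only on the sets $V_{k}$ and their symplectic geometry can characterize global analytic hypoellipticity.
\smallskip

\underline{\emph{Remark 2}:} Every rational $s>1$ is the exact threshold in some instance of Theorem \ref{global}. Choose $r>s$, solve \eqref{s0} for the ratio $(p-1)/(q-1)\in(0,1)$, and write this ratio with a large denominator.
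\smallskip

\underline{\emph{Remark 3}:} Our results concern the sufficiency of Treves' conditions in dimensions $n\geq 3$. They do not decide necessity, or the case $n=2$. The family in \cite{BoveMughetti20a} also allows higher powers of $t$ in the last field. For these the maximum principle used below is not available, and we do not treat them.

\section{Estimates for the Fourier coefficients}

Expand a distribution on $\T^{d}\times\T$ as $u=\sum u_{k}(x)e^{ikt}$, and set $w_{k}=ku_{k}$. The $k$-th coefficient of $\sin t\,\partial_{t}u$ is $\frac{1}{2}(w_{k-1}-w_{k+1})$. Using this twice gives
\begin{equation}\label{fourier}
(Pu)_{k}=(-\Delta+k^{2}A)u_{k}-\tfrac{1}{4}B\,(Dw)_{k}\;,
\end{equation}
where
\[
(Dw)_{k}=(k+1)(w_{k+2}-w_{k})-(k-1)(w_{k}-w_{k-2})\;.
\]
The coefficient of $w_{-1}$ in $(Dw)_{1}$ vanishes, as does that of $w_{1}$ in $(Dw)_{-1}$, and $w_{0}=0$. So the equations with $k\geq 1$ involve only positive frequencies. We will also use that
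\begin{equation}\label{coercive}
Q_{k}(v)\geq Q_{1}(v)\geq c\|v\|_{H^{1}}^{2}\;,\qquad k\geq 1\;.
\end{equation}
This follows from Rellich's lemma, because $Q_{1}$ vanishes on no nonzero function.

The first lemma absorbs the commutator terms by means of the multiplier estimate, as in \cite{Straube08}. We use an exponential weight in the manner of \cite{Agmon82} in place of powers of $T$.

\begin{lemma}\label{upper}
Assume \eqref{mult}. If $u\in C^{\infty}$ and $f=Pu\in G^{s}$, then there are $C,\lambda>0$ such that $\|u_{k}\|\leq Ce^{-\lambda|k|^{1/s}}$ for all $k$.
\end{lemma}

\emph{Proof}: Since $P$ has real coefficients, it suffices to consider $k\geq 1$. Let $0<\lambda\leq 1/2$ and $N\in\mathbb{N}$. Set $\varphi_{k}=\lambda\min(k,N)^{1/s}$ and $z_{k}=e^{\varphi_{k}}w_{k}$. Pair \eqref{fourier} with $e^{2\varphi_{k}}w_{k}$, sum over $k\geq 1$, and sum by parts. All sums converge, because $u$ is smooth and $\varphi$ is bounded. We obtain
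\begin{equation}\label{energy}
\sum_{k\geq 1}\frac{Q_{k}(z_{k})}{k}+\frac{1}{4}\sum_{k\geq 0}(k+1)\int BR_{k}=\mathrm{Re}\sum_{k\geq 1}(e^{\varphi_{k}}f_{k},z_{k})\;,
\end{equation}
where
\[
R_{k}=\mathrm{Re}\left[(w_{k+2}-w_{k})\,\overline{(e^{2\varphi_{k+2}}w_{k+2}-e^{2\varphi_{k}}w_{k})}\right]\;.
\]
We have $R_{0}\geq 0$. For $k\geq 1$, the increment $\delta_{k}=\varphi_{k+2}-\varphi_{k}$ satisfies $0\leq\delta_{k}\leq 2\lambda k^{1/s-1}\leq 1$, and
\[
R_{k}=|z_{k}|^{2}+|z_{k+2}|^{2}-2\cosh\delta_{k}\,\mathrm{Re}(z_{k+2}\overline{z_{k}})\geq-\delta_{k}^{2}\left(|z_{k}|^{2}+|z_{k+2}|^{2}\right)\;.
\]
By \eqref{mult}, the second term in \eqref{energy} is therefore at least
\[
-8\lambda^{2}\sum_{k\geq 1}k^{2/s-1}\int B|z_{k}|^{2}\geq-8C\lambda^{2}\sum_{k\geq 1}\frac{Q_{k}(z_{k})}{k}\;.
\]
Take $\lambda$ so small that $8C\lambda^{2}\leq 1/2$, and absorb this term. Then \eqref{coercive} and the Cauchy-Schwarz inequality give
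\[
\sum_{k\geq 1}k^{-1}\|z_{k}\|^{2}\leq C'\sum_{k\geq 1}k\,e^{2\lambda k^{1/s}}\|f_{k}\|^{2}\;,
\]
with $C'$ independent of $N$. For small $\lambda$ the right hand side is finite, because $f\in G^{s}$. Now let $N\to\infty$. $\Box$
\smallskip

For the lower bound, we need solutions with nonnegative Fourier coefficients. In the next two lemmas, $k$ runs over the odd positive integers.

\begin{lemma}\label{positive}
Let $f_{k}\geq 0$ be numbers with $\sum kf_{k}^{2}<\infty$. There are functions $w_{k}\in H^{1}(\T^{d})$, $w_{k}\geq 0$, such that $u=\sum k^{-1}w_{k}e^{ikt}$ belongs to $\mathcal{L}^{2}$ and $Pu=\sum f_{k}e^{ikt}$.
\end{lemma}

\emph{Proof}: Consider the real sequences $w=(w_{k})$ in $H^{1}(\T^{d})$ for which
\[
E(w,w)=\sum_{k}\frac{Q_{k}(w_{k})}{k}+\frac{1}{4}\sum_{k}(k+1)\int B\,(w_{k+2}-w_{k})^{2}
\]
is finite. By \eqref{coercive}, they form a Hilbert space with inner product $E$, and $z\mapsto\sum f_{k}\int z_{k}$ is a bounded functional on it. So there is $w$ with $E(w,z)=\sum f_{k}\int z_{k}$ for all $z$. Choosing $z$ with a single nonzero entry $v$ gives
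\begin{equation}\label{weak}
k^{-1}Q_{k}(w_{k},v)-\frac{1}{4}\int Bv\,(Dw)_{k}=f_{k}\int v\;.
\end{equation}
Since $\sum k^{-1}\|w_{k}\|^{2}<\infty$, we have $u\in\mathcal{L}^{2}$. By \eqref{fourier} and \eqref{weak}, $Pu$ has the required coefficients at odd positive frequencies. Its other coefficients vanish, by the observation following \eqref{fourier}.

Let $w^{-}$ be the sequence with entries $\max(-w_{k},0)$. It has finite energy. For real numbers, $(a-b)(a^{-}-b^{-})\leq-(a^{-}-b^{-})^{2}$. Hence
\[
0\leq\sum f_{k}\int w_{k}^{-}=E(w,w^{-})\leq-E(w^{-},w^{-})\;,
\]
and $w^{-}=0$. $\Box$
\smallskip

When $B\not\equiv 0$, the best constant in the multiplier estimate at frequency $\tau$ is the reciprocal of
\begin{equation}\label{mu}
\mu(\tau)=\inf\left\{Q_{\tau}(v)\;:\;v\in H^{1}(\T^{d}),\ \int B|v|^{2}=1\right\}\;.
\end{equation}
The function $\mu$ is positive and nondecreasing, and \eqref{mult} says that $\mu(\tau)\geq c\tau^{2/s}$. The next lemma shows that $\mu$ limits the decay of the solutions just constructed.

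\begin{lemma}\label{lower}
Assume $B\not\equiv 0$, and let $f_{k}$ and $w_{k}$ be as in Lemma \ref{positive}. Let $K<\Lambda$ be odd positive integers, set $\nu=3+2\sqrt{\mu(\Lambda)}$, and assume $\nu\leq K/2$. Then
\[
\|B\|_{\infty}\|w_{\Lambda-2}\|_{\infty}\geq 6\Lambda^{-2}e^{-\nu\Lambda/K}f_{K}\;.
\]
\end{lemma}

\emph{Proof}: Write $\mu=\mu(\Lambda)$. By \eqref{coercive} and Rellich's lemma, the infimum in \eqref{mu} is attained at some $v$. Replacing $v$ by $|v|$, we may assume $v\geq 0$. Then $\int v>0$, and $Q_{\Lambda}(z,v)=\mu\int Bvz$ for all $z\in H^{1}$. Set
\[
m_{k}=\int Bv\,w_{k}\geq 0\;.
\]
For $k\leq\Lambda$, the signs of $v$ and $w_{k}$ give
\[
Q_{k}(w_{k},v)=\mu m_{k}-(\Lambda^{2}-k^{2})\int Av\,w_{k}\leq\mu m_{k}\;.
\]
So \eqref{weak} yields the scalar inequality
\begin{equation}\label{scalar}
\frac{\mu}{k}\,m_{k}-\frac{1}{4}(Dm)_{k}\geq f_{k}\int v\geq 0\;,\qquad k\leq\Lambda\;.
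\end{equation}
Take $k=K$ and drop the terms that contain $m_{K\pm 2}$. Since $\mu/K\leq K/2$, we find
\begin{equation}\label{start}
Km_{K}\geq f_{K}\int v\;.
\end{equation}

Next set $\gamma=\nu/K\leq 1/2$ and $\psi_{k}=e^{-\gamma k}-e^{-\gamma\Lambda}$. For $k\geq K$ we have $k\gamma\geq\nu\geq 3$, and so
\begin{align*}
e^{\gamma k}(D\psi)_{k}&=2k(\cosh 2\gamma-1)-2\sinh 2\gamma\\
&\geq 4k\gamma^{2}-5\gamma\;\geq\;2k\gamma^{2}\;\geq\;2\nu^{2}/k\;\geq\;4\mu/k\;.
\end{align*}
Thus $(\mu/k)\psi_{k}-\frac{1}{4}(D\psi)_{k}\leq 0$ for $k\geq K$. The difference
\[
d_{k}=m_{k}-m_{K}e^{\gamma K}\psi_{k}
\]
is nonnegative at $k=K$ and at $k=\Lambda$. In between, it satisfies $(\mu/k)d_{k}-\frac{1}{4}(Dd)_{k}\geq 0$, which is impossible at a negative minimum. Hence $d_{k}\geq 0$ for $K\leq k\leq\Lambda$. In particular,
\[
m_{\Lambda-2}\geq m_{K}e^{-\gamma\Lambda}(e^{2\gamma}-1)\geq\frac{6}{K}\,e^{-\gamma\Lambda}m_{K}\;.
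\]
Combine this with \eqref{start} and with $m_{\Lambda-2}\leq\|B\|_{\infty}\|w_{\Lambda-2}\|_{\infty}\int v$, and divide by $\int v$. $\Box$

\section{Proof of Theorem \ref{main}}

Assume first that \eqref{mult} holds, and let $Pu\in G^{s}$. Then $u$ is smooth, by \cite{Hormander67}, and Lemma \ref{upper} gives $\|\partial_{t}^{j}u\|\leq C^{j+1}j!^{s}$ for all $j$. To pass to all derivatives, we use the $G^{s}$ wave front set $WF_{s}$ (\cite{HormanderI}, section 8.4). Denote the variables dual to $(x,t)$ by $(\xi,\tau)$. Given a point, choose cutoff functions $\chi_{N}$ that are supported in a fixed chart, equal one on a fixed neighborhood of the point, and satisfy $|\partial_{t}^{j}\chi_{N}|\leq C(CN)^{j}$ for $j\leq N$. By the Leibniz rule,
\[
|\tau|^{N}\,|\widehat{\chi_{N}u}(\xi,\tau)|\leq C(CN^{s})^{N}\;.
\]
Therefore $WF_{s}(u)\subset\{\tau=0\}$. For an operator with analytic coefficients, $WF_{s}(u)$ is contained in the union of $WF_{s}(Pu)$ and the characteristic variety (\cite{HormanderI}, Theorem 8.6.1). Here the first set is empty, and the second lies in $\{\xi=0\}$. So $WF_{s}(u)$ is empty, and $u\in G^{s}$.

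Now assume that \eqref{mult} fails. Then $B\not\equiv 0$, and $\liminf_{\tau\to\infty}\tau^{-2/s}\mu(\tau)=0$. Because $\mu$ is nondecreasing, there are odd integers $\Lambda_{j}\to\infty$ such that
\[
\epsilon_{j}:=\nu_{j}\Lambda_{j}^{-1/s}\rightarrow 0\;,\qquad\text{where }\ \nu_{j}=3+2\sqrt{\mu(\Lambda_{j})}\;.
\]
Note that $\sqrt{\epsilon_{j}}\,\Lambda_{j}\geq\sqrt{\Lambda_{j}}\to\infty$. After passing to a subsequence, we can choose strictly increasing odd integers $K_{j}$ with
\[
\sqrt{\epsilon_{j}}\,\Lambda_{j}\leq K_{j}\leq 2\sqrt{\epsilon_{j}}\,\Lambda_{j}\;.
\]
For large $j$ we have $K_{j}<\Lambda_{j}$ and $\nu_{j}/K_{j}\leq\sqrt{\epsilon_{j}}\leq 1/2$. Moreover,
\begin{equation}\label{small}
\nu_{j}\Lambda_{j}/K_{j}+K_{j}^{1/s}\leq\left(\sqrt{\epsilon_{j}}+(2\sqrt{\epsilon_{j}})^{1/s}\right)\Lambda_{j}^{1/s}=o(\Lambda_{j}^{1/s})\;.
\end{equation}
The function
\[
f(t)=\sum_{j}e^{-K_{j}^{1/s}}e^{iK_{j}t}
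\]
belongs to $G^{s}$. Let $u$ be the solution of $Pu=f$ from Lemma \ref{positive}. By Lemma \ref{lower} and \eqref{small},
\[
\|u_{\Lambda_{j}-2}\|_{\infty}\geq\exp\left(-o(\Lambda_{j}^{1/s})\right)\;.
\]
The coefficients of a function in $G^{s}$ satisfy $\|u_{k}\|_{\infty}\leq Ce^{-c|k|^{1/s}}$ for some $c>0$. Hence $u\notin G^{s}$.

Finally, let $s=1$. If $B\leq CA$, then \eqref{mult} holds. Conversely, letting $\tau\to\infty$ in \eqref{mult} gives $\int B|v|^{2}\leq C\int A|v|^{2}$ for all $v\in H^{1}$, so that $B\leq CA$. $\Box$

\section{Operators whose Poisson strata are symplectic}

The operator in Theorem \ref{global} has the form \eqref{P}, with $d=n-1$ and
\begin{equation}\label{AB}
A=\sum_{i}(\sin x_{i})^{2(r-1)}+(\sin y)^{2(q-1)}\;,\qquad B=(\sin y)^{2(p-1)}\;.
\end{equation}

\begin{lemma}\label{strata}
For the operators in Theorems \ref{global} and \ref{local}, $V_{1}$ is a symplectic manifold, $V_{1}=\dots=V_{r-1}$, and $V_{r}=\emptyset$. The Poisson strata are therefore the connected components of $V_{1}$. The sets $V_{k}$ do not change when the last field is omitted.
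\end{lemma}

\emph{Proof}: Let $Z$ be the finite set of points $(x,y)$ at which all $\sin x_{i}$ and $\sin y$ vanish. (For $P_{0}$, let $Z=\{0\}$.) With $(\xi,\eta,\tau)$ dual to $(x,y,t)$, we have
\[
V_{1}=\{(x,y)\in Z,\ \xi=0,\ \eta=0,\ \tau\neq 0\}\;.
\]
The symplectic form restricts to $d\tau\wedge dt$ on $V_{1}$, which is nondegenerate.

Apart from $\partial_{x_{i}}$ and $\partial_{y}$, each field has the form $c\,\partial_{t}$, where $c$ vanishes to order at least $r-1$ along $Z$. A bracket with $\partial_{x_{i}}$ or $\partial_{y}$ lowers this order by at most one. A bracket with one of the other fields does not lower it. So every bracket of length $k$, $2\leq k<r$, has the form $c\,\partial_{t}$ with $c=0$ along $Z$, and $V_{k}=V_{1}$. On the other hand, $r-1$ brackets of $\partial_{x_{1}}$ with $(\sin x_{1})^{r-1}\partial_{t}$ (or with $x^{r-1}\partial_{t}$) give a field that equals $\pm(r-1)!\,\partial_{t}$ along $Z$. Hence $V_{r}=\emptyset$. The last field was not used to determine either $V_{1}$ or $V_{r}$. $\Box$

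\begin{lemma}\label{size}
For $A$ and $B$ as in \eqref{AB}, there are $c,C>0$ such that $c\tau^{2/s_{0}}\leq\mu(\tau)\leq C\tau^{2/s_{0}}$ for $\tau\geq 1$.
\end{lemma}

\emph{Proof}: It suffices to consider large $\tau$. Set $\theta=(p-1)/(q-1)$, so that $1/s_{0}=(1-\theta)/r+\theta$. Also set
\[
\delta_{1}=\tau^{-1/r}\;,\qquad\delta_{2}=\tau^{-(r-1)/(r(q-1))}\geq\delta_{1}\;.
\]

Where $x_{1}$ has distance at least $\delta_{1}$ from the zeros of the sine, we have $\tau^{2}(\sin x_{1})^{2(r-1)}\gtrsim\delta_{1}^{-2}$. On the remaining two intervals, use the one dimensional inequality
\[
\int_{|x_{1}|<\delta_{1}}|v|^{2}\lesssim\delta_{1}^{2}\int_{|x_{1}|<2\delta_{1}}|\partial_{x_{1}}v|^{2}+\int_{\delta_{1}<|x_{1}|<2\delta_{1}}|v|^{2}
\]
and its translate by $\pi$. This gives $Q_{\tau}(v)\gtrsim\tau^{2/r}\|v\|^{2}$, and hence
\[
Q_{\tau}(v)\gtrsim\int\left(\tau^{2/r}+\tau^{2}(\sin y)^{2(q-1)}\right)|v|^{2}\;.
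\]Since $a+b\geq a^{1-\theta}b^{\theta}$ for $a,b\geq 0$, the expression in parentheses is at least $\tau^{2/s_{0}}B$. This is the lower bound.

For the upper bound, fix a nonzero $\chi\in C_{0}^{\infty}(-1,1)$, and take $v=\chi(y/\delta_{2})\prod_{i}\chi(x_{i}/\delta_{1})$. Then
\[
Q_{\tau}(v)\lesssim\left(\delta_{1}^{-2}+\delta_{2}^{-2}+\tau^{2}\delta_{1}^{2(r-1)}+\tau^{2}\delta_{2}^{2(q-1)}\right)\|v\|^{2}\lesssim\tau^{2/r}\|v\|^{2}\;,
\]
while $\int B|v|^{2}\gtrsim\delta_{2}^{2(p-1)}\|v\|^{2}$. Since $\tau^{2/r}\delta_{2}^{-2(p-1)}=\tau^{2/s_{0}}$, the upper bound follows. $\Box$
\smallskip

By Lemma \ref{size}, estimate \eqref{mult} holds exactly when $s\geq s_{0}$. Theorem \ref{global} now follows from Theorem \ref{main} and Lemma \ref{strata}. $\Box$

\section{On the local problem}

On the line, the field $t\partial_{t}$ acts as a translation in the logarithm of the frequency. (The same observation underlies Barrett's analysis of the worm domains in \cite{Barrett92}.) The argument of section 3 then has a continuous version.

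Let $U'\subset\subset U$ be concentric balls in $\R^{d}$, and let $A,B\geq 0$ be smooth on $\overline{U}$, with $B\not\equiv 0$ on $U'$. Define $Q_{\tau}$ by integration over $U$. Define $\mu(\tau)$ by \eqref{mu}, with $H_{0}^{1}(U')$ in place of $H^{1}(\T^{d})$.

\begin{proposition}\label{line}
Let $s\geq 1$, and suppose that $\liminf_{\tau\to\infty}\tau^{-2/s}\mu(\tau)=0$. Then there are $f\in G^{s}(\R)$ and $u\in\mathcal{L}^{2}_{loc}(U\times\R)$ such that
\begin{equation}\label{lineeq}
\left(-\Delta_{x}-A\partial_{t}^{2}-B(t\partial_{t})^{2}\right)u=f(t)\;,
\end{equation}
and $u$ is not of class $G^{s}$ in any neighborhood of $\overline{U'}\times\{0\}$.
\end{proposition}

\emph{Proof}: Choose $\Lambda_{j}\to\infty$ such that $\epsilon_{j}=\nu_{j}\Lambda_{j}^{-1/s}\to 0$, where now $\nu_{j}=1+\sqrt{\mu(\Lambda_{j})}$. Set $K_{j}=\sqrt{\epsilon_{j}}\,\Lambda_{j}\geq\sqrt{\Lambda_{j}}$. After passing to a subsequence, we may assume $K_{j}\geq e^{j}$. Let $I_{j}=[\log K_{j}-1,\log K_{j}]$, and put
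\[
g(\sigma)=\sum_{j}e^{-K_{j}^{1/s}}\mathbf{1}_{I_{j}}(\sigma)\;,\qquad f(t)=\int e^{ite^{\sigma}}g(\sigma)\,d\sigma\;.
\]
Then $|f^{(N)}|\leq\sum_{j}K_{j}^{N}e^{-K_{j}^{1/s}}\leq C^{N+1}N!^{s}$, so $f\in G^{s}$.

We first construct $u$. Let $\mathcal{H}$ be the space of real $w\in\mathcal{L}^{2}(\R;H_{0}^{1}(U))$ for which
\[
E(w,w)=\iint\left(|\nabla_{x}w|^{2}+e^{2\sigma}Aw^{2}+|\partial_{\sigma}(\sqrt{B}\,w)|^{2}\right)dx\,d\sigma
\]
is finite. By Poincar\'{e}'s inequality, $E(w,w)\geq c\|w\|^{2}$, and $\mathcal{H}$ is a Hilbert space. Let $w\in\mathcal{H}$ satisfy $E(w,z)=\iint gz$ for all $z\in\mathcal{H}$. Thus
\begin{equation}\label{weq}
\left(-\Delta_{x}+e^{2\sigma}A-B\partial_{\sigma}^{2}\right)w=g\;.
\end{equation}
Taking $z=w^{-}$ shows that $w\geq 0$. Next take $z=e^{2\varphi}w$, with $\varphi=\lambda\min(|\sigma|,N)$. For small $\lambda>0$, independent of $N$,
\[
E(w,e^{2\varphi}w)=E(e^{\varphi}w,e^{\varphi}w)-\iint B(\varphi')^{2}e^{2\varphi}w^{2}\geq\frac{c}{2}\,\|e^{\varphi}w\|^{2}\;.
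\]
Letting $N\to\infty$ gives $e^{\lambda|\sigma|}w\in\mathcal{L}^{2}$. So $w\in\mathcal{L}^{1}(\R;\mathcal{L}^{2}(U))$, and
\[
u(x,t)=\int e^{ite^{\sigma}}w(x,\sigma)\,d\sigma
\]
is a continuous function of $t$ with values in $\mathcal{L}^{2}(U)$.

To verify \eqref{lineeq}, let $\phi\in C_{0}^{\infty}(U\times\R)$ and set $\Phi(x,\sigma)=\int\phi(x,t)e^{ite^{\sigma}}dt$. Since $t\partial_{t}e^{ite^{\sigma}}=\partial_{\sigma}e^{ite^{\sigma}}$, the left hand side of \eqref{lineeq}, applied to $\phi$, equals
\[
\iint w\left(-\Delta_{x}+e^{2\sigma}A-B\partial_{\sigma}^{2}\right)\Phi\;dx\,d\sigma\;.
\]
The function $\Phi$, its derivatives, and $e^{2\sigma}\Phi$ are bounded, and $w$ is integrable. We may therefore apply \eqref{weq} to $\Phi$ multiplied by a cutoff in $\sigma$, and then remove the cutoff. The result is $\iint g\Phi=\iint f\phi$, as required.

We now bound $w$ from below. Fix a large $j$, drop the subscript, and write $\ell=\log\Lambda$. Let $v\geq 0$ attain the infimum $\mu=\mu(\Lambda)$, and extend it by zero outside $U'$. By elliptic regularity, $v$ is smooth on $\overline{U'}$, and its outer normal derivative is nonpositive. Green's formula therefore gives
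\[
Q_{\tau}(z,v)\leq Q_{\Lambda}(z,v)\leq\mu\int Bvz\;,\qquad 0\leq z\in H_{0}^{1}(U)\,,\ \ 0<\tau\leq\Lambda\;.
\]
The function $m(\sigma)=\int Bv\,w(\cdot,\sigma)\,dx$ is nonnegative and lies in $H^{1}(\R)\cap\mathcal{L}^{1}(\R)$. Test the equation for $w$ with $v(x)\eta(\sigma)$, where $\eta\geq 0$ is supported in $(-\infty,\ell)$. Since $\mu\leq\nu^{2}$, we obtain
\[
-m''+\nu^{2}m\geq g\int v\qquad\text{on }(-\infty,\ell)\;.
\]
The Dirichlet Green function of $-\partial_{\sigma}^{2}+\nu^{2}$ on this half line is positive. For $\sigma'\leq\sigma$, it equals $\nu^{-1}e^{-\nu(\ell-\sigma')}\sinh\nu(\ell-\sigma)$. For large $j$, the interval $I_{j}$ lies to the left of $\ell-2$, and $\ell-\sigma'\leq 1+\frac{1}{2}\log(1/\epsilon)$ for $\sigma'\in I_{j}$. So for $\ell-2\leq\sigma\leq\ell-1$, the maximum principle yields
\begin{equation}\label{mlower}
\frac{m(\sigma)}{\int v}\geq\exp\left(-\nu\left(1+\tfrac{1}{2}\log(1/\epsilon)\right)-K^{1/s}\right)=\exp\left(-o(\Lambda^{1/s})\right)\;.
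\end{equation}

Suppose that $u$ were of class $G^{s}$ near $\overline{U'}\times\{0\}$. Then
\[
h(t)=\int Bv\,u(\cdot,t)\,dx=\int e^{ite^{\sigma}}m(\sigma)\,d\sigma
\]
would be smooth near $0$, with $|h^{(N)}(0)|\leq C^{N+1}N!^{s}\int v$ and $C$ independent of $j$. If the Fourier transform of a finite positive measure is smooth near $0$, then the measure has moments of all orders, and they are given by the derivatives at $0$. Hence
\[
(\Lambda/e^{2})^{N}\int_{\ell-2}^{\ell-1}m\,d\sigma\leq\int e^{N\sigma}m\,d\sigma\leq C^{N+1}N!^{s}\int v
\]
for all $N$. Taking $N$ to be the integer part of a small multiple of $\Lambda^{1/s}$ gives $\int_{\ell-2}^{\ell-1}m\leq C'e^{-c\Lambda^{1/s}}\int v$, with $c>0$ and $C'$ independent of $j$. This contradicts \eqref{mlower} for large $j$. $\Box$
\smallskip

\emph{Proof of Theorem \ref{local}}: The statement about the strata is in Lemma \ref{strata}. Apply Proposition \ref{line} with $d=2$, with balls centered at the origin, and with
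\[
A=x^{2(r-1)}+y^{2(q-1)}\;,\qquad B=y^{2(p-1)}\;.
\]
For large $\tau$, the test function in the proof of Lemma \ref{size} is supported in $U'$, and the same computation gives $\mu(\tau)\leq C\tau^{2/s_{0}}$. So the hypothesis of the proposition holds for $s<s_{0}$. The operator $P_{0}$ is elliptic where $(x,y)\neq 0$, so the solution $u$ is of class $G^{s}$ there. If $u$ were also of class $G^{s}$ near the origin, it would be of class $G^{s}$ near $\overline{U'}\times\{0\}$, contrary to the proposition. $\Box$

\end{document}
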